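\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\dplus}{\mathrm{d}_+}

\newtheorem{ccounter}{ccounter}[section]
\newtheorem{thm}[ccounter]{Theorem}
\newtheorem{lem}[ccounter]{Lemma}
\newtheorem{prop}[ccounter]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[ccounter]{Definition}

\title{The dynamical exponent of the critical Ising Model\\ on sparse Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the critical slowing down of the Glauber dynamics for the Ising model on $G(n,d/n)$, for every $d>1$. At $\beta_c=\tanh^{-1}(1/d)$ the continuous time chain mixes in time $n^{1/2+o(1)}$. The best previous upper bound was an unspecified power of $n$. More generally, the mixing time is $n^{o(1)}\min\{\sqrt n,|\beta_c-\beta|^{-1}\}$ throughout the high temperature phase and the critical window. The proof follows the derivative of a stochastic localization with respect to its initial field, bounds the fluctuations of this derivative on the tree of self-avoiding walks, and concludes by monotonicity.
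\end{abstract}

\section{Introduction}
Lyons~\cite{Lyons} proved that the Ising model on a Galton--Watson tree with mean offspring $d>1$ has its phase transition at the inverse temperature $\beta_c$ given by
\[
d\tanh(\beta_c)=1.
\]
The same value separates fast from slow mixing of the Glauber dynamics on the Erd\H{o}s--R\'enyi graph $G(n,d/n)$. At $\beta_c$ itself the dynamics should slow down by a power of $n$, and the basic question is to find that power. We show that it is $1/2$, as on the complete graph, and we also find the rate of slowing down as $\beta\uparrow\beta_c$. Time is continuous, with each vertex updated at rate one, so time $n^{1/2}$ corresponds to $n^{3/2}$ updates.

\begin{thm}\label{main}
Fix $d>1$ and $A,\eta>0$. With probability tending to one, $G\sim G(n,d/n)$ has the following property. For every $0\le\beta\le\beta_c+A/\sqrt n$, the mixing time of the Glauber dynamics for the Ising model on $G$ satisfies
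\[
\frac{n^{-\eta}}{n^{-1/2}+|\beta_c-\beta|}\ \le\ \tmix\ \le\ \frac{n^{\eta}}{n^{-1/2}+|\beta_c-\beta|},
\]
and so does the relaxation time. In particular, $\tmix=n^{1/2+o(1)}$ at $\beta=\beta_c$. The upper bound also holds in every external field $h$ with $\|h\|_\infty\le n$.
\end{thm}

For fixed $0<\beta<\beta_c$, Mossel and Sly~\cite{MS} showed that the mixing time on $G(n,d/n)$ is $n^{\Theta(1/\log\log n)}$, because of vertices of large degree. Some subpolynomial factor in Theorem~\ref{main} is therefore necessary. For fixed $\beta>\beta_c$ mixing is exponentially slow~\cite{DM}. On the complete graph, where the dynamics reduces to a birth and death chain, the critical behavior was found in~\cite{LLP,DLP}.

The first polynomial bounds at criticality on sparse graphs came from the log-Sobolev inequality of Bauerschmidt and Dagallier~\cite{BD} and the localization schemes of Chen and Eldan~\cite{CE}. Graphs of bounded degree were treated in \cite[Example 6.19]{BBD}, by Prodromidis and Sly~\cite{PS1}, and by Chen, Chen, Yin and Zhang~\cite{CCYZ}; see also~\cite{Pei}. For $G(n,d/n)$, Prodromidis and Sly proved that $\tmix\le n^{D}$ for some unspecified $D=D(d)$~\cite{PS2}, and later that $\tmix$ is at least of order $\sqrt n$~\cite{PS3}. Theorem~\ref{main} shows that their lower bound has the correct exponent. We do not remove the factor $n^{o(1)}$ at $\beta_c$, and our method does not reach the critical lattice model in dimensions three and four.

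The upper bounds above run a localization that lowers the inverse temperature from $\beta_c$ to $\beta_c-t$ while creating a random external field, and they bound the covariance matrix by its worst case over that field. This gives a bound $K/t$, and the constant $K$ ends up in the exponent. We use the worst case only for $t$ near the two ends of its range. In between, we follow the derivative $v_t$ of the random field with respect to its initial value. The covariance matrix applied to $v_t$ is a martingale, and a third cumulant estimate on the tree of Weitz~\cite{Weitz} shows that this martingale hardly moves. The bound on $v_t$ then shows that the dynamics can dissipate a positive external field at the optimal rate, which gives mixing from the extremal states.

Several ingredients have precedents. Localizations started from different fields were coupled by Klartag and Lehec~\cite{KL} for log-concave measures, and the localization equation for the Ising model on a tree was analyzed by Nam, Sly and Zhang~\cite{NSZ}. The auxiliary chain $K$ below is a proximal sampler, as in~\cite{CCYZ}. Our comparison of it with the Glauber dynamics is a form of the censoring inequality of Peres and Winkler~\cite{PW}. Related uses of censoring appear in Feng and Yang~\cite{FY} and in Ganguly and Gheissari~\cite{GG}.

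\section{Proof of the Main Theorem}
\subsection{Basic Definitions}
Here we fix notation, state four lemmas, and deduce Theorem~\ref{main} from them. We take $n$ large and $\eta\le1/10$, and $C$ denotes constants depending only on $d$ and $A$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_\infty$ for the maximum norm of a vector or the largest absolute row sum of a matrix. The sign $\le$ between vectors or matrices is meant entrywise. Paths are always self-avoiding.

\begin{defn}
Let $G=(V,E)$ have $n$ vertices.
\begin{itemize}
\item We index the temperature by $t=\beta_c-\beta$. For $t\le\beta_c$ and $z\in\R^V$, the Ising model is the measure on $\{-1,1\}^V$ given by
\[
\mu_{t,z}(\sigma)\propto\exp\Big((\beta_c-t)\sum_{xy\in E}\sigma_x\sigma_y+\sum_{x\in V}z_x\sigma_x\Big).
\]
Its mean vector is $m_t(z)$ and its covariance matrix is $\Sigma_t(z)=\nabla m_t(z)$.
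\item The Glauber dynamics has generator $\sum_x(\E_x-I)$, where $\E_x$ is the conditional expectation given the spins off $x$. Its semigroup is $T^{t,z}_s$, its inverse spectral gap is $\trel$, and $\tmix$ is the first time at which it is within total variation distance $1/4$ of $\mu_{t,z}$ from every start.
\item $N$ is the $V\times E$ incidence matrix, with entries $0$ and $1$, and $Q=NN^{T}$. The diagonal matrix $D$ has entries $\max(1,\deg x)$. Note that $\|D^{-1/2}QD^{-1/2}\|\le2$.
\item $P_k(x,y)$ is $d^{-k}$ times the number of paths of length $k$ from $x$ to $y$. With $c_0=2/\sinh(2\beta_c)$, we set
\[
\Gamma_t=\sum_{k\ge0}e^{-c_0tk}P_k,\qquad
\widehat\Gamma_t=\sum_{k\ge0}\sqrt{k+1}\,e^{-c_0tk}P_k,\qquad
\rho(t)=\|D^{1/2}\Gamma_tD^{1/2}\|.
\]
\end{itemize}
\end{defn}

Since $\log\tanh$ is concave, for all $t\le\beta_c$ we have
\begin{equation}\label{tangent}
\tanh(\beta_c-t)\le d^{-1}e^{-c_0t}.
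\end{equation}
We use the standard monotone coupling freely. It shows that $\mu_{t,z}$ is stochastically increasing in $z$, and that $T^{t,z}_s\phi(\sigma)$ is increasing in $(\sigma,z)$ whenever $\phi$ is increasing. By reversibility, the dynamics preserves the class of measures with an increasing density.

\begin{defn}\label{good}
Let $\chi(t)=(n^{-1/2}+|t|)^{-1}$ and
\[
L=(\log n)^7,\qquad t_-=-A/\sqrt n,\qquad t_0=L^{11}/\sqrt n,\qquad t_1=L^{-11}.
\]
We call $G$ \textbf{good} if the following hold.
\begin{enumerate}
\item[(G1)] All degrees are at most $L$.
\item[(G2)] For $t\in[t_-,\beta_c]$, we have $\|\Gamma_t\|_\infty\le L\chi(t)$ and $\max_x|\Gamma_t(x,\cdot)|\le L$.
\item[(G3)] For $t\in[t_0,t_1]$, we have $\max_x|\widehat\Gamma_t(x,\cdot)|^2\le L^2(1+n^{-1}t^{-3})$.
\item[(G4)] $\int_{t_-}^{t_0}\rho(t)\dd t+\int_{t_1}^{\beta_c}\rho(t)\dd t\le\eta\log n$.
\end{enumerate}
\end{defn}

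\begin{lem}\label{graph}
With probability tending to one, $G(n,d/n)$ is good.
\end{lem}

The upper bound will be proved for every good graph. It uses the following form of stochastic localization, in which each edge $xy$ reports $\sigma_x+\sigma_y$ through Gaussian noise (see~\cite{CE,EM}).

\begin{thm}\label{SL}
Let $\sigma\sim\mu_{\eps,z}$, let $B$ be an independent Brownian motion in $\R^E$, and for $t\in[\eps,\beta_c]$ put $z_t=z+(t-\eps)Q\sigma+NB_{t-\eps}$. Given the process up to time $t$, the law of $\sigma$ is $\nu_t=\mu_{t,z_t}$. Moreover, for a Brownian motion $W$ in $\R^E$,
\begin{equation}\label{SDE}
\dd z_t=Q\,m_t(z_t)\dd t+N\dd W_t,\qquad z_\eps=z,
\end{equation}
and $\dd\nu_t(\sigma)=\nu_t(\sigma)\langle N^T(\sigma-m_t(z_t)),\dd W_t\rangle$. In particular $\E\nu_t=\mu_{\eps,z}$.
\end{thm}

The drift in \eqref{SDE} is smooth and globally Lipschitz, so the solution is a smooth function of $z$ for each path of $W$. Our main estimate bounds its dependence on $z$.

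\begin{lem}\label{flow}
Let $G$ be good, let $\eps\in[t_-,t_1)$ and $h\in\R^V$, and put $U=L^{13}n^{2\eta}\chi(\eps)$. Let $z^a_t$ solve \eqref{SDE} from $z^a_\eps=h+a\one$, with the same $W$ for all $a$. Then for any $a'<a$,
\[
\PR\big(z^a_{t_1}-z^{a'}_{t_1}\le2U(a-a')\one\big)\ge1-n^{-10}.
\]
\end{lem}

Once the localization has reached $t_1$, the dynamics is fast in any field.

\begin{lem}\label{inner}
Let $G$ be good and $t\in[t_1,\beta_c]$. For all $z$, $\sigma$ and $s$,
\[
\|T_s^{t,z}(\sigma,\cdot)-\mu_{t,z}\|_{\mathrm{TV}}\le\big(n^2+\|z\|_1\big)^{1/2}\exp\big(-\tfrac12n^{-2\eta}s\big).
\]
\end{lem}

Fix $\eps<t_1$ and $h$. Given $\sigma$, let $Z=h+(t_1-\eps)Q\sigma+NB_{t_1-\eps}$, and define two Markov kernels by
\[
K(\sigma,\cdot)=\E\,\mu_{t_1,Z},\qquad R_s(\sigma,\cdot)=\E\,T_s^{t_1,Z}(\sigma,\cdot).
\]
Since $Z$ is increasing in $\sigma$, the kernel $K$ maps increasing functions to increasing functions.

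\begin{lem}\label{censor}
If $\pi$ has an increasing density with respect to $\mu_{\eps,h}$, then $\pi T_s^{\eps,h}$ is stochastically dominated by $\pi R_s$.
\end{lem}

The lower bound rests on the following consequence of \cite[Theorem 1.2]{PS3}.

\begin{thm}\label{magn}
For $G\sim G(n,d/n)$, the law of $n^{-3/4}\sum_x\sigma_x$ under $\mu_{0,0}$ converges in distribution to a random probability measure with a density. In particular, $\|\Sigma_0(0)\|\ge\sqrt n/\log n$ with probability tending to one.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} given Lemmas \ref{graph} and \ref{flow}--\ref{censor}]
Let $\eps=\beta_c-\beta$. Since $\trel\log2\le\tmix$, it is enough to bound $\tmix$ above and $\trel$ below.

\emph{Upper bound.} Let $G$ be good, let $\|h\|_\infty\le n$, and put $s=24n^{2\eta}\log n$. If $\eps\ge t_1$, then Lemma~\ref{inner} gives $\tmix\le s$, which suffices. So assume $\eps<t_1$. Write $\mu^a=\mu_{\eps,h+a\one}$ and
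\[
\dplus(\pi,\pi')=\sup\{\pi(\phi)-\pi'(\phi):\ \phi\text{ increasing},\ 0\le\phi\le1\}.
\]
This quantity satisfies the triangle inequality, and it does not increase when $K$ is applied to both measures.

The key point is that one step of $K$ removes a fixed fraction of an added field. If $\sigma\sim\mu^a$, then $Z+a\one$ has the law of $z^a_{t_1}$ by Theorem~\ref{SL}. Hence
\[
\mu^aK=\E\,\mu_{t_1,\,z^a_{t_1}-a\one},\qquad\text{while}\qquad\mu^{a'}=\E\,\mu_{t_1,\,z^{a'}_{t_1}}.
\]
Take $a>0$ and $a'=(1-\frac1{2U})a$. By Lemma~\ref{flow}, $z^a_{t_1}-a\one\le z^{a'}_{t_1}$ with probability at least $1-n^{-10}$, and so
\begin{equation}\label{step}
\dplus(\mu^aK,\mu^{a'})\le n^{-10}.
\end{equation}

Let $\pi_j$ be the law at time $js$ of the Glauber dynamics for $\mu^0$ started from all plus. It has an increasing density. Since $\E\|Z\|_1\le2n^2$, Lemma~\ref{inner} shows that $R_s(\sigma,\cdot)$ and $K(\sigma,\cdot)$ are within $n^{-10}$ in total variation. Lemma~\ref{censor} therefore gives $\dplus(\pi_{j+1},\pi_jK)\le n^{-10}$. With $a_j=3n(1-\frac1{2U})^j$, we obtain from \eqref{step} that
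\[
\dplus(\pi_{j+1},\mu^{a_{j+1}})\le\dplus(\pi_j,\mu^{a_j})+2n^{-10}.
\]
Under $\mu^{a_0}$ all spins are plus with probability at least $1-ne^{-2n}$. For $J=\lceil24U\log n\rceil\le n$ we have $a_J\le3n^{-11}$, so $\mu^{a_J}$ is within $n^{-9}$ of $\mu^0$. Hence $\dplus(\pi_J,\mu^0)\le n^{-8}$.

The same argument with $-h$ in place of $h$ controls the chain started from all minus. Under the monotone coupling, the two extremal chains therefore differ at time $Js$ with probability at most $2n^{-7}$. Thus $\tmix\le Js\le n^{5\eta}\chi(\eps)$, and $\eta$ is arbitrary.

\emph{Lower bound.} Let $h=0$ and write $\Sigma_t=\Sigma_t(0)$. The function $\langle\xi,\sigma\rangle$ has Dirichlet form at most $|\xi|^2$, so $\trel\ge\|\Sigma_\eps\|$. For $\eps\le0$, Griffiths' inequality gives $\|\Sigma_\eps\|\ge\|\Sigma_0\|$. For $\eps>0$, Lebowitz' inequality~\cite{Leb} gives $-\partial_t\Sigma_t\le\Sigma_tA_G\Sigma_t$, where $A_G$ is the adjacency matrix. Testing this on a nonnegative top eigenvector gives $-\partial_t\|\Sigma_t\|\le L\|\Sigma_t\|^2$ for almost every $t$, so $\|\Sigma_\eps\|^{-1}\le\|\Sigma_0\|^{-1}+L\eps$. In both cases Theorem~\ref{magn} yields $\trel\ge\chi(\eps)/L$.
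\end{proof}

\subsection{Proof of Lemma \ref{flow}}
We first bound the second and third cumulants in an arbitrary field. Below, $\partial_v$ is the derivative in $z$ in the direction $v$.

\begin{prop}\label{cumulant}
For every graph, every $t\le\beta_c$ and all $z,v\in\R^V$,
\[
0\le\Sigma_t(z)\le\Gamma_t,\qquad
|\partial_v\Sigma_t(z)(x,y)|\le\|\Gamma_t\|_\infty\|v\|_\infty\,\widehat\Gamma_t(x,y).
\]
\end{prop}

We use Weitz's tree of self-avoiding walks~\cite{Weitz}, written as a recursion. The constants $b_\gamma$ come from the frozen leaves that close cycles.

\begin{thm}\label{Weitz}
Fix $x\in V$. Let $\theta=\tanh(\beta_c-t)$ and $\varphi(\lambda)=\tanh^{-1}(\theta\tanh\lambda)$. There are constants $b_\gamma$, indexed by the paths $\gamma$ from $x$ and independent of $z$, with the following property. Define
\[
\lambda_\gamma=z_{\mathrm{end}(\gamma)}+b_\gamma+\sum_{\gamma'}\varphi(\lambda_{\gamma'}),
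\]
where $\gamma'$ runs over the paths that extend $\gamma$ by one step. Then $m_t(z)_x=\tanh\lambda_{(x)}$, where $(x)$ is the path of length zero.
\end{thm}

\begin{proof}[Proof of Proposition \ref{cumulant}]
For $\alpha\in(0,1]$ let $\kappa_\alpha(\lambda)=\log(1+\alpha\sinh^2\lambda)\ge0$. Then $\tanh'=e^{-\kappa_1}$ and $\varphi'=\theta e^{-\kappa_{1-\theta^2}}$. Writing $S=\sinh^2\lambda$, we also have
\begin{equation}\label{kappa}
\kappa_\alpha'(\lambda)^2=4\cdot\frac{\alpha S}{1+\alpha S}\cdot\frac{\alpha+\alpha S}{1+\alpha S}\le4\big(1-e^{-\kappa_\alpha(\lambda)}\big)\le4\kappa_\alpha(\lambda).
\end{equation}
For a path $\gamma$ from $x$, let $\gamma_i$ be its initial segment of length $i$. The chain rule gives
\[
\Sigma_t(z)(x,y)=\sum_{\gamma:\,x\to y}\theta^{|\gamma|}e^{-\mathcal K(\gamma)},\qquad
\mathcal K(\gamma)=\kappa_1(\lambda_{\gamma_0})+\sum_{i=1}^{|\gamma|}\kappa_{1-\theta^2}(\lambda_{\gamma_i}).
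\]
Together with \eqref{tangent}, this proves the first claim. The same expansion, started from any node of the tree, gives $|\partial_v\lambda_{\gamma_i}|\le\|\Gamma_t\|_\infty\|v\|_\infty$. By \eqref{kappa} and Cauchy--Schwarz,
\[
|\partial_ve^{-\mathcal K(\gamma)}|\le2\sqrt{\mathcal K(\gamma)}\,e^{-\mathcal K(\gamma)}\sqrt{|\gamma|+1}\,\|\Gamma_t\|_\infty\|v\|_\infty.
\]
Since $2\sqrt ue^{-u}\le1$ for $u\ge0$, summing over $\gamma$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flow}]
Fix $a$, and write $\Sigma_t=\Sigma_t(z^a_t)$, $v_t=\partial_az_t^a$ and $u_t=\Sigma_tv_t$. Differentiating \eqref{SDE} gives
\begin{equation}\label{v}
\dot v_t=Q\Sigma_tv_t=Qu_t,\qquad v_\eps=\one,
\end{equation}
so $v_t$ and $u_t$ are nonnegative. The log partition function $\Phi_t(z)$ of $\mu_{t,z}$ satisfies
\[
\partial_t\Phi+\tfrac12\mathrm{Tr}(Q\nabla^2\Phi)+\tfrac12\langle\nabla\Phi,Q\nabla\Phi\rangle=|E|.
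\]
Differentiating this twice in $z$ and applying It\^o's formula, we get
\[
\dd\Sigma_t=-\Sigma_tQ\Sigma_t\dd t+\sum_y\partial_y\Sigma_t\,(N\dd W_t)_y.
\]
In $\dd u_t$ this drift cancels against \eqref{v}. Since third derivatives of $\Phi$ are symmetric,
\begin{equation}\label{u}
\dd u_t(x)=\sum_y\partial_{v_t}\Sigma_t(x,y)\,(N\dd W_t)_y.
\end{equation}

Let $t_*=\max(\eps,t_0)$. We claim that, deterministically,
\begin{equation}\label{early}
\|u_t\|_\infty\le U\quad\text{for }t\in[\eps,t_*],\qquad\text{and}\qquad t_*U\ge1.
\end{equation}
If $\eps\ge t_0$, this follows from $\|u_\eps\|_\infty\le L\chi(\eps)$ and $\eps\chi(\eps)\ge1/2$. Suppose $\eps<t_0$. From $0\le\dot v_t\le Q\Gamma_tv_t$ we get
\[
\frac{\mathrm d}{\mathrm dt}|D^{-1/2}v_t|\le2\rho(t)\,|D^{-1/2}v_t|.
\]
By (G1) and (G4), $|v_t|\le L^{1/2}n^{2\eta}\sqrt n$ for $t\le t_0$. By (G2), $\|u_t\|_\infty\le L^{3/2}n^{2\eta}\sqrt n$. As $\chi(\eps)\ge\sqrt n/(2L^{11})$, this proves \eqref{early}.

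Let $\tau$ be the first time at which $\|u_t\|_\infty=2U$. Recall that $\|Q\|\le\|Q\|_\infty\le2L$. For $t_*\le t\le\min(\tau,t_1)$ we have $t-\eps\le2t$, so \eqref{v} and \eqref{early} give
\begin{equation}\label{vsup}
\|v_t\|_\infty\le1+8LtU\le9LtU.
\end{equation}
By \eqref{u}, Proposition~\ref{cumulant}, (G2) and (G3), the quadratic variation of $u_t(x)$ grows on this interval at rate at most
\[
2L\cdot(L/t)^2\cdot(9LtU)^2\cdot L^2(1+n^{-1}t^{-3})=162\,L^7U^2(1+n^{-1}t^{-3}).
\]
The integral of this over $[t_0,t_1]$ is at most $200L^{-4}U^2$. For $\tau\le t_1$ to occur, some coordinate of $u$ must increase by $U$ after time $t_*$. The exponential martingale inequality therefore gives
\[
\PR(\tau\le t_1)\le n\exp(-L^4/400).
\]
If $\tau>t_1$, then $\|v_{t_1}\|_\infty\le U$ by \eqref{vsup}. In any case, \eqref{v} and (G2) give
\[
\|v_{t_1}\|_\infty\le\exp\Big(2L^2\int_{t_-}^{t_1}\chi(t)\dd t\Big)\le\exp(2L^3).
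\]
Hence $\E(\|v_{t_1}\|_\infty-U)_+\le n^{-10}$ for every $a$. Finally, $z^a_{t_1}-z^{a'}_{t_1}$ is the integral of $v_{t_1}$ over the initial shifts in $[a',a]$. Since $U\ge1$, Markov's inequality applied to the integral of $(\|v_{t_1}\|_\infty-U)_+$ completes the proof.
\end{proof}

\subsection{Proofs of Lemmas \ref{inner} and \ref{censor}}
The first proof is the entropy conservation argument of~\cite{BD,CE}. We include it because we need the norm $\rho$ in the conclusion. Write $\Ent_\nu f=\nu(f\log f)-\nu(f)\log\nu(f)$, and let $\Ent_x$ be the same functional conditionally on the spins off $x$.

\begin{proof}[Proof of Lemma \ref{inner}]
Let $\nu=\mu_{t,z}$, and let $(\nu_r)_{t\le r\le\beta_c}$ be its localization from Theorem~\ref{SL}. For $f>0$, let $b_r$ be the difference between the means of $N^T\sigma$ under $f\nu_r/\nu_r(f)$ and under $\nu_r$. By It\^o's formula,
\[
-\frac{\mathrm d}{\mathrm dr}\E\,\Ent_{\nu_r}f=\tfrac12\E\big[\nu_r(f)|b_r|^2\big].
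\]
By Proposition~\ref{cumulant}, $\|N^T\Sigma_r(z')N\|\le2\rho(r)$ for every field $z'$. So the centered log-Laplace transform of $N^T\sigma$ under $\nu_r$ is at most $\rho(r)|\xi|^2$ at every $\xi\in\R^E$. The variational formula for entropy then gives $\nu_r(f)|b_r|^2\le4\rho(r)\Ent_{\nu_r}f$. The measure $\nu_{\beta_c}$ is a product, so Gr\"onwall's inequality, (G4) and tensorization give
\[
\Ent_\nu f\le n^{2\eta}\,\E\,\Ent_{\nu_{\beta_c}}f\le n^{2\eta}\sum_x\E\,\nu_{\beta_c}(\Ent_xf)\le n^{2\eta}\sum_x\nu(\Ent_xf).
\]
The last step holds because further conditioning decreases the expected entropy.

By Jensen's inequality, $\Ent_xf$ is at most the conditional covariance of $f$ and $\log f$. Hence relative entropy decays along the Glauber dynamics at rate at least $n^{-2\eta}$. Initially it is at most $\log(1/\min\nu)\le2(n^2+\|z\|_1)$. Pinsker's inequality finishes the proof.
\end{proof}

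\begin{proof}[Proof of Lemma \ref{censor}]
Let $f$ be the density of $\pi$ and let $\phi$ be increasing. Sample $\sigma\sim\mu_{\eps,h}$ and then $Z$, so that the law of $\sigma$ given $Z$ is $\mu_{t_1,Z}$. For $0\le r\le s$ put
\[
f_r(\sigma)=T_r^{\eps,h}f(\sigma),\qquad g_r(\sigma,Z)=T^{t_1,Z}_{s-r}\phi(\sigma),\qquad\Psi(r)=\E[f_rg_r].
\]
Both $f_r$ and $g_r$ are increasing in all their arguments. We have $\Psi(0)=\pi R_s(\phi)$ and, by reversibility, $\Psi(s)=\pi T_s^{\eps,h}(\phi)$. It remains to show that $\Psi'\le0$.

Let $\sigma_{-x}$ denote the spins off $x$, and let $\bar g_x=\E[g_r\mid\sigma_{-x},Z]$. Then
\[
\Psi'(r)=\sum_x\E\big[\E[f_r\mid\sigma_{-x}]\,g_r-f_r\bar g_x\big]=-\sum_x\E\big[\big(f_r-\E[f_r\mid\sigma_{-x}]\big)\,\E[\bar g_x\mid\sigma]\big].
\]
The function $\bar g_x$ does not depend on $\sigma_x$ and is increasing in $Z$, while $Z$ is increasing in $\sigma_x$. So $\E[\bar g_x\mid\sigma]$ is increasing in $\sigma_x$. Given $\sigma_{-x}$, each expectation in the last sum is thus the covariance of two increasing functions of one spin, which is nonnegative.
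\end{proof}

\subsection{Proof of Lemma \ref{graph}}
Let $G\sim G(n,d/n)$. With high probability all degrees are at most $\log n$, which gives (G1). The other properties come from moments of path counts, which we compute by adding one path at a time.

Let $H$ be a fixed subgraph of the complete graph, with $|H|$ vertices, and let $n_j^H(x)$ be the number of paths of length $j$ in $H$ from $x$. The \emph{weight} of a path $\gamma$ in the complete graph is $d^{-|\gamma|}\PR(\gamma\subset G\mid H\subset G)$. An \emph{ear} of $\gamma$ is a subpath with both ends in $H$ and with no edge or interior vertex in $H$. A path starting in $H$ alternates between segments in $H$, possibly of length zero, and ears. It may end with a \emph{tail}, which leaves $H$ and does not return.

\begin{prop}\label{ears}
Let $x,y$ be vertices of $H$, and suppose $\sum_{j\le k}d^{-j}n^H_j(w)\le F$ for all vertices $w$ of $H$. Consider the paths of length $k$ from $x$.
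\begin{enumerate}
\item Those with no ear and with an initial segment of length $j$ have total weight at most $d^{-j}n_j^H(x)$.
\item Those with an ear have total weight at most $F(e^{F|H|k/n}-1)$.
\item Those with an ear that end at $y$ have total weight at most $F^2n^{-1}e^{F|H|k/n}$.
\end{enumerate}
\end{prop}

\begin{proof}
Tails with a given start and length have total weight at most $1$, which proves the first claim. Ears with given ends and length have total weight at most $1/n$. If there are $m\ge1$ ears, we have at most $k^m/m!$ choices for their lengths and $|H|^m$ for their far ends. The $m+1$ segments contribute at most $F^{m+1}$, and the length of the tail is then determined. Summing over $m$ gives the second claim. For the third, choose the last segment backwards from $y$. This determines both the far end and the length of the last ear.
\end{proof}

Set
\[
p=\lceil\log n\rceil,\qquad\ell=\lceil2\log_dn\rceil,\qquad r=\lfloor\tfrac1{10}\log_dn\rfloor.
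\]
Call a graph \emph{tangle-free} if each of its balls of radius $2r$ contains at most one cycle. This property passes to subgraphs. If $G$ is not tangle-free, it contains four breadth-first paths from a common root, each of length at most $2r$, together with two further edges joining their ends. The expected number of these is at most $Cr^Cd^{8r}/n$. So $G$ is tangle-free with high probability.

In a tangle-free graph, for any vertex $x$, any path $\gamma$ of length at most $r$, and any $j\le r$,
\begin{equation}\label{twelve}
\text{at most $12$ paths of length $j$ from $x$ end on $\gamma$.}
\end{equation}
Indeed, if one such path exists, then $\gamma$ and all such paths lie in the ball of radius $2r$ around $x$. Deleting at most one edge $e$ turns this ball into a tree. A path from $x$ avoids $e$ or crosses it in one of two directions. In each of these three cases the path is determined by its endpoint, and that endpoint lies on a fixed sphere of the tree. Finally, $\gamma$ splits into at most two geodesics of the tree, and each meets a sphere at most twice.

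Call $H$ \emph{admissible} if it is tangle-free and is a union of at most $2p+2$ paths of length at most $2\ell$. Cutting these paths into pieces of length at most $r$ and using \eqref{twelve}, we get $n^H_j(x)\le Cp$ for $j\le r$. By concatenation, $n_j^H(x)\le(Cp)^C$ for $r<j\le2\ell$. Hence, for admissible $H$,
\begin{equation}\label{adm}
n_j^H(x)\le Cp\,d^{j/4}\quad(j\le2\ell),\qquad F_H(x):=\sum_{j\le2\ell}d^{-j}n_j^H(x)\le Cp.
\end{equation}

We apply this as follows. Let $X$ be a normalized count of paths, or of pairs of paths, of length at most $2\ell$, with at most two prescribed roots. Suppose that for every admissible $H$ containing the roots, the terms of $X$ whose union with $H$ is admissible have total weight at most $b$. Expanding $X^p$ and summing over one factor at a time gives $\E[X^p;\,G\text{ tangle-free}]\le b^p$. Therefore
\begin{equation}\label{moment}
\PR(X>e^4b,\ G\text{ tangle-free})\le n^{-4}.
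\end{equation}

\begin{proof}[Proof of (G2) and (G3)]
By Proposition~\ref{ears}, \eqref{adm} and \eqref{moment}, with high probability we have, for all $x,y$ and all $k\le2\ell$,
\[
(P_k\one)(x)\le Cp,\qquad P_k(x,y)\le Cp^2(d^{-k/2}+1/n).
\]
In particular, the entries of $P_\ell$ are at most $Cp^2/n$. For $k>2\ell$ we use $P_k\le P_\ell P_{k-2\ell}P_\ell$. Put $\omega_k=Cp^4$ for $k\le2\ell$, and $\omega_k=Cp^4n^{-1}\one^TP_{k-2\ell}\one$ for $k>2\ell$. Then for all $k$,
\begin{equation}\label{omega}
\|P_k\|_\infty\le\omega_k,\qquad P_k(x,y)\le\omega_k(d^{-k/2}+1/n),\qquad|P_k(x,\cdot)|\le\omega_k(d^{-k/4}+n^{-1/2}).
\end{equation}
Self-avoidance gives $\E\,\one^TP_j\one\le ne^{-j^2/2n}$, so
\begin{equation}\label{Eomega}
\E\,\omega_k\le Cp^4e^{-k^2/4n}.
\end{equation}
Also $\omega_k=0$ for $k\ge n+2\ell$. By Markov's inequality and a union bound over $O(\log n)$ dyadic scales, with high probability
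\[
\sum_{k<2^j}\omega_k\le p^62^j\quad\text{for all }j\ge0,\qquad\sum_k\omega_ke^{c_0Ak/\sqrt n}\le p^6\sqrt n.
\]
The first bound gives $\sum_k\omega_k(k+1)^\alpha e^{-c_0tk}\le Cp^6t^{-1-\alpha}$ for $0<t\le\beta_c$ and $\alpha\in\{0,\frac12\}$. The second gives $\sum_k\omega_ke^{-c_0tk}\le p^6\sqrt n$ for all $t\ge t_-$. Summing \eqref{omega} over $k$ now proves (G2) and (G3), since $Cp^6\le L$.
\end{proof}

\begin{proof}[Proof of (G4)]
Let $\rho_k=\|D^{1/2}P_kD^{1/2}\|$. The left side of (G4) is at most $C\sum_kw_k\rho_k$, where
\[
w_k=e^{c_0Ak/\sqrt n}\min\Big\{t_0,\frac1{k+1}\Big\}+\frac{e^{-c_0t_1k}}{k+1}.
\]
We show that this sum is $o(\log n)$ in probability, treating four ranges of $k$.

\emph{Bounded $k$.} Let $B(x,k)$ be the ball of radius $k$ around $x$. For fixed $k$ and tangle-free $G$, we have $\rho_k\le\|P_kD\|_\infty\le C\max_x|B(x,k+1)|$. The size of this ball is dominated by that of generations $0,\dots,k+1$ of a branching process with $\mathrm{Bin}(n,d/n)$ offspring. Iterating the bound $\E e^{u\,\mathrm{Bin}(n,d/n)}\le\exp(d(e^u-1))$ shows that every exponential moment of this size is bounded uniformly in $n$. A union bound over $x$ gives
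\begin{equation}\label{bounded}
\rho_k=o(\log n)\quad\text{in probability, for each fixed }k.
\end{equation}

\emph{The range $1\le k\le\ell$.} Since $\rho_k$ is the spectral radius of $P_kD$, we have $\rho_k^2\le\max_x(P_kDP_kD\one)(x)$. By \eqref{twelve} with $j=1$, in a tangle-free graph the end of a path of length $k$ has at most $C$ neighbors on that path. Every other neighbor extends the path. Hence
\[
(P_kDP_kD\one)(x)\le C\sum_{k_1,k_2\in\{k,k+1\}}X_{k_1,k_2}.
\]
Here $X_{k_1,k_2}$ is $d^{-k_1-k_2}$ times the number of pairs of paths $(\gamma,\gamma')$ of lengths $k_1,k_2$, where $\gamma$ starts at $x$ and $\gamma'$ starts at the vertex $\gamma(k)$ reached by $\gamma$ after $k$ steps.

Let $H$ and $H\cup\gamma$ be admissible. By Proposition~\ref{ears}, the total weight of the paths $\gamma'$, given $H\cup\gamma$, is at most $2F_{H\cup\gamma}(\gamma(k))\le Cp$. Suppose that $\gamma$ has no ear and that its initial segment has length at most $k/2$. Then $\gamma(k)$ lies on the tail, at least $k/2$ steps from $H$, so
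\[
F_{H\cup\gamma}(\gamma(k))\le C+Cp\,d^{-k/2}.
\]
These $\gamma$ have total weight at most $Cp$. By \eqref{adm} and Proposition~\ref{ears}, all other $\gamma$ have total weight at most $Cp\,d^{-3k/8}+Cp^C/n$. So \eqref{moment} applies with $b=C(p+p^2d^{-3k/8})$, and with high probability
\[
\rho_k\le C\big(\sqrt p+p\,d^{-3k/16}\big)\quad\text{for all }1\le k\le\ell.
\]
In this range $w_k\le C/(k+1)$. Use \eqref{bounded} for $k\le k_0$ and the last display for $k>k_0$, and then let $k_0\to\infty$. This gives $\sum_{k\le\ell}w_k\rho_k=o(\log n)$.

\emph{The range $\ell<k\le\sqrt n$.} We use $\rho_k^2\le\sum_{x,y}D_{xx}D_{yy}P_k(x,y)^2$. Given that two paths from $x$ to $y$ are present, $D_{xx}D_{yy}$ has expectation at most $C$. The choices of the first path, over all $x$ and $y$, have total weight at most $n$. Apply Proposition~\ref{ears} with $H$ equal to this path, so that $F\le C$ and $|H|=k+1$. The choices of the second path then have total weight at most $d^{-k}+C/n$. Hence
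\begin{equation}\label{HS}
\E\rho_k^2\le C\quad\text{for }\ell<k\le\sqrt n.
\end{equation}
The $w_k$ in this range sum to $O(\log\log n)$, so its contribution has expectation $O(\log\log n)$.

\emph{The range $k>\sqrt n$.} Here $w_k\le Cn^{-1/2}e^{c_0Ak/\sqrt n}$. Let $\psi=\log\log n$ and $m=\lfloor\sqrt n/2\rfloor$. By \eqref{HS}, with high probability $\rho_m\le\psi$ and $\sum_{m\le j<2m}\rho_j\le\psi m$. Since $P_{j+k}\le P_jDP_k$, we have $\rho_{j+k}\le\rho_j\rho_k$. Writing $k=qm+j$ with $m\le j<2m$, we find
\[
\sum_{\sqrt n<k\le\psi^{2/3}\sqrt n}w_k\rho_k\le\exp\big(C\psi^{2/3}\log\psi\big)=(\log n)^{o(1)}.
\]
For larger $k$ we use $\rho_k\le L\omega_k$, which follows from (G1) and \eqref{omega}. By \eqref{Eomega},
\[
\E\sum_{k>\psi^{2/3}\sqrt n}w_kL\omega_k\le CLp^4e^{-\psi^{4/3}/5}=o(1).
\]
This proves (G4), and with it Lemma~\ref{graph}.
\end{proof}

\end{document}
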